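\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,slashed}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bq}{\mathbf q}
\newcommand{\bp}{\mathbf p}
\newcommand{\mm}{\mathbf m}
\newcommand{\sA}{\slashed A}
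\newcommand{\sD}{\slashed D}
\newcommand{\Lb}{\underline L}
\newcommand{\ab}{\underline\alpha}
\newcommand{\Part}[2]{\smallskip\noindent\textbf{Part #1:} #2.}

\title[Scattering operator for the MKG equation]{The scattering operator for the Maxwell-Klein-Gordon equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct the scattering operator, from past to future null infinity, of the massless Maxwell-Klein-Gordon system (MKG) in $\R^{1+3}$, for smooth data of arbitrary size, charge and memory. For each $0<a<1$, the radiation fields which decay at the rate $a$ are in one to one correspondence with the Cauchy data which approach an odd homogeneous Maxwell field at the same rate. The radiation field obeys no compatibility condition and no decay is lost, in contrast with the construction of Dai-Mei-Wei-Yang. The scattering operator is therefore a bijection of a linear space of free data. We prove that it satisfies the antipodal matching conditions at spatial infinity, and that it preserves no rate $a>1$.
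\end{abstract}

\keywords{Maxwell-Klein-Gordon system; Scattering operator; Antipodal matching}
\subjclass[2020]{35L05, 35P25, 35Q61}
\maketitle

\section{Introduction}

The massless Maxwell-Klein-Gordon (MKG) system couples a real $1$-form $A$ on $\R^{1+3}$ to a complex scalar field $\phi$. With $D=\partial+iA$, $F=dA$ and the metric $\mm=\mathrm{diag}\{-1,1,1,1\}$, it reads
\begin{equation}\label{MKG}
\partial^\mu F_{\mu\nu}=-J_\nu:=-\Im(\phi\,\overline{D_\nu\phi}),\qquad \Box_A\phi:=D^\mu D_\mu\phi=0.
\end{equation}
It is invariant under the gauge transformations $(A,\phi)\mapsto(A-d\xi,e^{i\xi}\phi)$. By Gauss' law, a nonzero total charge forces $F$ to have a tail of size $r^{-2}$, where $r=|x|$.

Smooth data of any size give global solutions \cite{EM}. If the data are a Coulomb field plus a localized remainder, the solution decays like a linear wave \cite{YY,WYY}. It then leaves on null infinity a radiation field $R=(\cA,\Phi)$. Here $\cA(s,\cdot)$ is a $1$-form and $\Phi(s,\cdot)$ is a complex function on $\Sp$, and $s\in\R$. Dai, Mei, Wei and Yang \cite{DMWY} studied the converse problem and produced a solution from a large radiation field. The goal behind these works is a nonlinear version of Friedlander's theorem \cite{Fr}. One wants a bijection between Cauchy data and radiation fields, and hence an operator which turns incoming radiation into outgoing radiation.

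Two obstacles remained, both at spatial infinity. Define the functions on the sphere
\begin{equation}\label{qp}
\bq[R]=\int_\R\big(\Im(\Phi\,\overline{\partial_s\Phi})-\dv\cA\big)\,ds,\qquad \bp[R]=\int_\R\curl\cA\,ds .
\end{equation}
They combine the flux of charge in each direction with the electromagnetic memory $\int\cA\,ds$. First, the estimates of \cite{DMWY} near spatial infinity require that $\bq[R]$ be constant and that $\bp[R]$ vanish. This is a nonlinear condition of infinite codimension, and generic compactly supported radiation violates it. Second, even under this condition a large charge causes a loss of decay. So the backward and forward results do not combine into a map of one space onto itself. We remove both obstacles for smooth data.

\subsection{Statement of the main results}
Put $u=\frac{t-r}2$, $v=\frac{t+r}2$ and $\omega=x/r$. In the coordinates $(u,v,\omega)$ let
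\begin{equation}\label{comp}
\ab=F(\partial_u,\cdot)|_{T\Sp},\quad \alpha=F(\partial_v,\cdot)|_{T\Sp},\quad \rho=\tfrac12r^2F_{uv},\quad \sigma\,\mathrm{vol}_{\Sp}=F|_{T\Sp},\quad \psi=r\phi .
\end{equation}
These are tensors on the unit sphere, and $\nabla,\dv,\curl,\Delta$ refer to its metric. Thus $\ab,\alpha$ are $r$ times the usual null components, and $\rho,\sigma$ are $r^2$ times the usual ones.

For $a>0$, let $\cR^a$ be the Fr\'echet space of all smooth radiation fields with
\[
|(\langle s\rangle\partial_s)^j\nabla^k(\langle s\rangle\cA,\Phi)|\le C_{jk}\langle s\rangle^{-a}\qquad\text{for all }j,k .
\]
The value $a=0$ would be the scale invariant one.

A Cauchy datum is a smooth quadruple $d=(E,H,\phi_0,\phi_1)$ on $\R^3$ with $\partial^iH_i=0$ and $\partial^iE_i=\Im(\phi_0\overline{\phi_1})$. It prescribes $E_i=F_{0i}$, the magnetic field $H$, and $(\phi,D_t\phi)=(\phi_0,\phi_1)$ at $t=0$, in the gauge $x^iA_i(0,x)=0$. We write $d\in\cD^a$ if there are smooth vector fields $E^h,H^h$ on $\R^3\setminus\{0\}$, odd and homogeneous of degree $-2$, such that
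\begin{equation}\label{data}
|\partial^k(E-E^h,H-H^h)|+|D^k\phi_1|+r^{-1}|D^k\phi_0|\le C_kr^{-2-a-k}\qquad\text{for all }k\text{ and }r\ge1 .
\end{equation}
A subset of $\cD^a$ is bounded if each $C_k$, and each $C^k$ norm on $\{r\le2\}$, is bounded on it. Oddness is the parity condition of Regge-Teitelboim type \cite{RT,HT}. The Coulomb field and its boosts satisfy it.

The future temporal gauge is the one in which $A_0=0$ and $A(t,x)\to0$ as $t\to+\infty$ for each $x$. The past temporal gauge is defined in the same way with $t\to-\infty$. We fix the remaining constant phase by asking that the gauge function vanish at the origin. In these two gauges respectively, set
\[
\bR_+d\,(u,\omega)=\lim_{v\to+\infty}(\ab,\psi),\qquad \bR_-d\,(v,\omega)=\lim_{u\to-\infty}(\alpha,\psi).
\]

\begin{theorem}\label{T1}
Let $0<a<1$. For every $d\in\cD^a$ these gauges and limits exist, and the maps
\[
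\bR_\pm:\cD^a\longrightarrow\cR^a
\]
are bijections. They and their inverses send bounded sets to bounded sets, and are continuous on bounded sets for the $C^\infty_{loc}$ topology. If $(\cA,\Phi)=\bR_\pm d$, then
\begin{equation}\label{energy}
\int_{\R^3}\big(|E|^2+|H|^2+|D\phi_0|^2+|\phi_1|^2\big)\,dx=\int_{\R\times\Sp}\big(|\cA|^2+|\partial_s\Phi|^2\big)\,ds\,d\omega .
\end{equation}
\end{theorem}

The second result describes the scattering operator.

\begin{theorem}\label{T2}
The operator $\bS=\bR_+\circ\bR_-^{-1}$ is an energy preserving bijection of $\cR^a$ for each $0<a<1$. It is a homeomorphism of the Fr\'echet space $\bigcap_{0<b<a}\cR^b$ for each $0<a\le1$. For every $R$ in these spaces and every $\omega\in\Sp$,
\begin{equation}\label{match}
\bq[\bS R](\omega)=\bq[R](-\omega),\qquad \bp[\bS R](\omega)=-\bp[R](-\omega).
\end{equation}
\end{theorem}

The upper limit on $a$ cannot be raised.

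\begin{theorem}\label{T3}
There are arbitrarily small, smooth, compactly supported $R$ such that $\bS R=(0,\Phi_+)$ and $\lim_{s\to-\infty}s^2|\partial_s\Phi_+|>0$. In particular $\bS R\notin\cR^a$ for all $a>1$.
\end{theorem}

\begin{remark}
The identities \eqref{match} give two conservation laws for each direction $\omega$. The spherical mean of the first is the conservation of charge. The first is the classical form of the Ward identity which He, Mitra, Porfyriadis and Strominger \cite{HMPS} related to the soft photon theorem, and the second is its magnetic counterpart. See \cite{St}.
\end{remark}

\begin{remark}
The proof shows that $(\bq,\bp)$ and the tail $(E^h,H^h)$ determine each other linearly. The compatibility condition of \cite{DMWY} says exactly that the tail is a Coulomb field at rest. The range of weights in \cite[Theorem 1.2]{DMWY} corresponds to $0<a\le\frac12$.
\end{remark}

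\begin{remark}
We lose derivatives, so these theorems do not contain the finite regularity statements of \cite{DMWY,DY}. The endpoints $a=0$ and $a=1$ are not treated. Uniqueness is proved among solutions with the decay \eqref{int} for some $a>0$, and not among all finite energy solutions.
\end{remark}

\subsection{Related results}
For the Cauchy problem with a Coulomb tail, decay is due to Lindblad-Sterbenz \cite{LSt} for small data, and to Yang-Yu \cite{YY} and Wei-Yang-Yu \cite{WYY} for large data. He \cite{He} solved the backward problem for small data in the Lorenz gauge. Dai-Yang \cite{DY} extended the existence theorem of \cite{DMWY} to radiation with any positive rate of decay at timelike infinity. That theorem gives no control at spatial infinity. Lindblad-Schlue \cite{LS1,LS2} developed backward constructions for semilinear waves by means of approximate solutions. In \cite{LS2} they match radiation fields to homogeneous solutions in the exterior, an idea which we use.

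Large data scattering operators were obtained by conformal compactification for the cubic wave equation \cite{BSZ}. For the same approach to gauge fields see Baez \cite{Ba} and Nicolas-Taujanskas \cite{NT}. It requires the fields to extend across spatial infinity with finite energy, which excludes the $r^{-2}$ tails.

For Maxwell fields, antipodal matching has been derived from assumed asymptotics at spatial infinity in \cite{Her,CE,HT,Pr}. See \cite{FL} for subleading charges in the present model. Theorem \ref{T2} establishes these asymptotics for the nonlinear solution generated by arbitrary incoming radiation. Kadar-Kehrberger \cite{KK} built a scattering theory for a class of quasilinear wave equations in a neighborhood of spatial infinity, and proved antipodal matching for perturbations of the scalar wave equation. The mechanism of Theorem \ref{T3} is the one behind the failure of peeling in \cite{Ke}.

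\subsection{Strategy for the proof}
Near spatial infinity we subtract a homogeneous Maxwell field $F^h$ in place of the Coulomb field. It is determined by its odd Cauchy data, and also by its limit at either null infinity. This explains the parity condition and \eqref{match}. The field $F^h$ is large and scale invariant, so its effect on $\phi$ does not become small at large distance.

For the forward problem in the exterior we use the gauge $A_v=0$ and the weight $r^{1+a}e^{-\lambda t/r}$. The exponential factor is bounded above and below. It therefore absorbs the terms containing $F^h$ at no cost in decay.

In the interior we follow the strategy of \cite{WYY}: an inversion, weighted energy fluxes through light cones, and the representation formula of Eardley-Moncrief \cite{EM} (see also \cite{KR}). We need the exact rate $a$ for derivatives of all orders. To get it we identify spacetime with the Hermitian $2\times2$ matrices. The multiplier is then the power $1-a$ of the position matrix. By the L\"owner-Heinz inequality it defines a norm on tensors which is monotone along causal curves. One inequality for this norm controls all null components with their different weights.

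The backward problem is a small data problem near timelike infinity. Along the rest of null infinity we iterate the equations in the gauge $A_v=0$, and each step gains a factor $\langle u\rangle/v$. Related iterations appear in \cite{KK}. After many steps we can use an energy with the weight $(v/\langle u\rangle)^N$, and for large $N$ its bulk term absorbs all the large coefficients. A weight of this kind is used in \cite{DMWY}. Here it acts only on a remainder which is already small to high order, so no decay is lost.

\subsection{Organization of the paper}
Section \ref{S2} contains the notation and the homogeneous fields. Sections \ref{S3} and \ref{S4} treat the forward problem in the exterior and interior regions. Sections \ref{S5} and \ref{S6} give existence and uniqueness for the backward problem. The theorems are proved in Section \ref{S7}.

\section{Preparation}\label{S2}

\subsection{Notation}
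Fix $0<a<1$. Until Section \ref{S7} we study the half space $t\ge0$. All constants, and all choices of large parameters, are uniform on bounded subsets of $\cD^a$ or $\cR^a$. Put
\[
\tau_-=\langle u\rangle,\qquad\tau_+=\langle v\rangle,\qquad w=\tau_+/\tau_-,\qquad \cW=\{t\ge0,\ u\le v/2,\ v\ge1\}.
\]
In the wave zone $\cW$ we have $r\approx v$. Let $\zeta$ be a smooth function of $u/v$, equal to $1$ for $u\le v/4$ and to $0$ for $u\ge v/3$. It is only used for $v\ge1$.

The letter $Z$ denotes a translation, a Lorentz field $\Omega_{\mu\nu}$, or the scaling field $S$. Recall that $|\partial f|\lesssim\tau_-^{-1}\sum_Z|Zf|$. We write
\[
f=\cO(g)\qquad\text{if}\quad|Z^If|\le C_I\,g\ \text{ for all }I,
\]
and we write $\cO_A$ if charged fields are differentiated with $D_Z$. Spacetime tensors are measured by their Cartesian components. In $\cW$ one may equivalently differentiate with $\tau_-\partial_u$, $v\partial_v$ and $\nabla$, and this is how we treat tensors on $\Sp$.

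\subsection{Global regularity}
We use the following form of the theorem of Eardley and Moncrief.

\begin{proposition}[\cite{EM}]\label{EMthm}
Smooth data on $\R^3$ which satisfy the constraints generate a smooth solution of \eqref{MKG} on $\R^{1+3}$. The data on a ball determine it, up to gauge, in the domain of dependence of the ball. In the gauge $A_0=0$ the solution depends continuously on the data in $C^\infty_{loc}$.
\end{proposition}

In \cite{EM} the data lie in Sobolev spaces. To reduce to that case, multiply $(A,E,\phi_0,\phi_1)$ by a cutoff equal to $1$ on a large ball. If $f$ is the resulting defect in Gauss' law, correct $E$ by $r^{-2}\omega\int_0^r\lambda^2f(\lambda\omega)\,d\lambda$. This field vanishes on the ball and lies in every $H^k$. Finite speed of propagation completes the reduction. Since bounded sets in $C^\infty_{loc}$ are precompact, the proposition also gives uniform bounds on compact sets.

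\subsection{The equations in null coordinates}
Let $\sA$ be the angular part of $A$, let $\sD=\nabla+i\sA$, and let $\curl^*$ be the adjoint of $\curl$ on $\Sp$. In terms of \eqref{comp}, the system \eqref{MKG} and the identity $dF=0$ become
\begin{equation}\label{null}
\begin{aligned}
\partial_v\rho&=-\dv\alpha+\Im(\psi\overline{D_v\psi}),&\partial_u\rho&=\dv\ab-\Im(\psi\overline{D_u\psi}),\\
\partial_v\sigma&=\curl\alpha,&\partial_u\sigma&=\curl\ab,\\
r^2\partial_u\alpha&=-\nabla\rho-\curl^*\sigma+\Im(\psi\overline{\sD\psi}),\qquad&r^2\partial_v\ab&=\nabla\rho-\curl^*\sigma+\Im(\psi\overline{\sD\psi}),\\
r^2D_uD_v\psi&=\sD^2\psi+i\rho\psi,&r^2D_vD_u\psi&=\sD^2\psi-i\rho\psi .
\end{aligned}
\end{equation}
In the null gauge $A_v=0$, put $Y=(\sA,\psi)$. Then \eqref{MKG} is equivalent to the equation for $\partial_u\rho$ together with
\begin{equation}\label{red}
\begin{gathered}
\partial_v(\rho+\dv\sA)=\Im(\psi\overline{\partial_v\psi}),\qquad \partial_vA_u=-2r^{-2}\rho,\\
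r^2\partial_u\partial_vY=\cN:=\big(-\nabla\rho-\curl^*\curl\sA+\Im(\psi\overline{\sD\psi}),\ \ \sD^2\psi+i\rho\psi-ir^2A_u\partial_v\psi\big).
\end{gathered}
\end{equation}
To a radiation field $R=(\cA,\Phi)$ we associate
\begin{equation}\label{BQ}
\cB=-\int_u^\infty\cA\,ds,\qquad Q=\int_u^\infty\big(\Im(\Phi\overline{\partial_s\Phi})-\dv\cA\big)\,ds,\qquad Y_\infty=(\cB,\Phi).
\end{equation}

\subsection{Homogeneous Maxwell fields}

\begin{lemma}\label{hom}
Let $Q^h$ be a smooth function and $\cB^h$ a smooth $1$-form on $\Sp$. There is a solution $A^h$ of the vacuum Maxwell equations in $\{r>|t|\}$ with the following properties.
\begin{enumerate}
\item $A^h_v=0$, and $\sA^h$, $rA^h_u$, $\rho^h$ are smooth functions of $(z,\omega)\in[-1,1]\times\Sp$, where $z=t/r$. At $z=1$ we have $\sA^h=\cB^h$ and $\rho^h=Q^h$.
\item $(\rho^h,\sigma^h)(-1,\omega)=(\rho^h,\sigma^h)(1,-\omega)$.
\item The Cauchy data of $F^h=dA^h$ are odd and homogeneous of degree $-2$. The tail of each $d\in\cD^a$ arises in this way, from a unique pair $(Q^h,\curl\cB^h)$.
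\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi_l$ be the projection onto spherical harmonics of degree $l$, and let $P_l$ be the Legendre polynomial. Set
\[
(\rho^h,\sigma^h)=\sum_lP_l(z)\,\pi_l(Q^h,\curl\cB^h).
\]
The series converges with all derivatives, because $|P_l^{(k)}|\le(1+l)^{2k}$ on $[-1,1]$. On functions of $z$ we have $r^2\partial_u\partial_v=\partial_z(1-z^2)\partial_z$. So $\rho^h$ and $\sigma^h$ solve $r^2\partial_u\partial_vf=\Delta f$. Define $A^h$ by
\[
\dv(\sA^h-\cB^h)=Q^h-\rho^h,\qquad\curl\sA^h=\sigma^h,\qquad A^h_u=\int_v^\infty\frac{2\rho^h}{r^2}\,dv=\frac2{r(1-z)}\int_z^1\rho^h\,dz .
\]
The first line of \eqref{red} holds by definition. The divergence and the curl of the second line are the two wave equations above. The equation for $\partial_u\rho$ reads $2\partial_u\rho^h+\Delta A_u^h=0$. It holds because the left side is independent of $v$ and tends to zero. This proves (1), and (2) follows from $P_l(-1)=(-1)^l$.

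Let $E^h,H^h$ be homogeneous of degree $-2$ and divergence free. Their tangential parts are then divergence free on $\Sp$. So they are determined by their radial parts and by the curls of their tangential parts. Up to signs, these four functions are $(\rho,\sigma)$ and $\partial_z(\rho,\sigma)$ at $z=0$. The fields are odd exactly when the first pair is even and the second pair is odd.

For even $l$ we have $P_l'(0)=0$ and $|P_l(0)|\approx(1+l)^{-1/2}$. For odd $l$ we have $P_l(0)=0$ and $|P'_l(0)|\approx l^{1/2}$. Hence the series attains each smooth odd pair exactly once, provided $\sigma$ has mean zero. By the constraints, the tail of $d\in\cD^a$ is divergence free and has no magnetic flux. This proves (3).
\end{proof}

\section{The analysis in exterior region}\label{S3}

Let $d\in\cD^a$, and let $A^h$ be given by Lemma \ref{hom}(3). A dot denotes the difference from the solution $(A^h,0)$. For example, $\dot Y=(\sA-\sA^h,\psi)$.

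\begin{proposition}\label{ext}
Fix any finite number of derivatives in the notation $\cO$. For all large $U$, in a null gauge on $\{u\le-U\}$,
\[
\dot Y,\ \dot\rho,\ u\dot A_u=\cO(|u|^{-a}),\qquad \partial_v\dot Y=\cO(v^{-1-a}).
\]
\end{proposition}

\begin{proof}
\Part{1}{The data} On $\{t=0,\ r\ge1\}$ choose the gauge in which
\[
A_j-A_j^h=-\int_1^\infty\lambda x^i(F-F^h)_{ij}(\lambda x)\,d\lambda ,
\]
and extend it so that $A_v=0$. The spatial potential is a symbol of order $-1$. Hence \eqref{data} holds with $\partial$ in place of $D$. It follows that $\dot Y$, $\dot\rho$, $r\dot A_u=-2r\dot A_r$ and $r\partial_v\dot Y$ are symbols of order $-a$ on $t=0$. The equations \eqref{red} express their time derivatives through spatial ones. So the asserted bounds hold on $t=0$.

\Part{2}{The energy estimate} Fix a large $k$. Let $\|\cdot\|$ be the $H^k(\Sp)$ norm, defined by Lie derivatives along rotations. The space $H^k(\Sp)$ is an algebra. Put
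\[
\eta=\dot\rho+\dv\dot\sA,\qquad y=(\dot Y,\eta),\qquad M=(\dot\rho,\dot\sigma,\nabla\psi),\qquad \dot Y_v=\partial_v\dot Y .
\]
We work in $\{u\le-U,\ v\le\bar v\}$ under the bootstrap ansatz $\|y\|\le1$. Since $\partial_v\eta=\Im(\psi\overline{\partial_v\psi})$, we have $\|\partial_vy\|\lesssim\|\dot Y_v\|$.

Pair the equation for $\partial_u\dot Y_v$ with $\dot Y_v$. Integrate by parts on the sphere and use $\dv\partial_v\dot\sA=\partial_v\eta-\partial_v\dot\rho$. Note that $\|(\sD^2-\Delta)\psi\|\lesssim\|M\|+\|y\|$, because $\dv\dot\sA=\eta-\dot\rho$. We obtain
\begin{equation}\label{ee}
\partial_u\|\dot Y_v\|^2+r^{-2}\partial_v\|M\|^2\lesssim r^{-2}\|\dot Y_v\|\big(\|M\|+\|y\|\big)+\big(r^{-1}+\|\dot A_u\|\big)\|\dot Y_v\|^2 .
\end{equation}
The constant depends on $F^h$ and is not small.

Let $\kappa=r^{1+a}e^{-\lambda z}$. As $\partial_uz\ge1/r$ and $\partial_vz\ge0$, we have
\[
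-\partial_u\kappa\ge\lambda\kappa r^{-1},\qquad-\partial_v(\kappa r^{-2})\ge(1-a)\kappa r^{-3}.
\]
The second inequality gives Hardy's inequality along each outgoing ray, with a constant independent of $\lambda$:
\[
\int\kappa r^{-3}\|y\|^2dv\lesssim|u|^{-1-a}+\int\kappa r^{-1}\|\dot Y_v\|^2dv .
\]
For $u_0\le-U$ define
\[
\mathcal E(u_0)=\sup_{u\le u_0}\int\kappa\|\dot Y_v\|^2dv+\iint_{u\le u_0}\kappa r^{-3}\|M\|^2\,du\,dv .
\]
Multiply \eqref{ee} by $\kappa$ and integrate. The data contribute $O(|u_0|^{-a})$. For large $\lambda$, the bulk terms absorb every error except the one containing $\dot A_u$. Fix such a $\lambda$, so that $\kappa\approx r^{1+a}$. The equation for $\partial_vA_u$ gives
\[
\int_{u\le u_0}\sup_v\|\dot A_u\|\,du\lesssim|u_0|^{-a}+\iint r^{-2}\|M\|\lesssim|u_0|^{-a}+|u_0|^{-a/2}\mathcal E(u_0)^{1/2}.
\]
Therefore
\[
\mathcal E(u_0)\lesssim|u_0|^{-a}+\big(U^{-a}+U^{-a/2}\mathcal E(u_0)^{1/2}\big)\mathcal E(u_0),\qquad\|y\|\lesssim|u|^{-a}+|u|^{-a/2}\mathcal E(u)^{1/2}.
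\]
For large $U$, continuity in $\bar v$ yields $\mathcal E(u_0)\lesssim|u_0|^{-a}$ and $\|y\|\lesssim|u|^{-a}$. This closes the ansatz.

\Part{3}{The transport estimates} Each step below loses a bounded number of angular derivatives, which is harmless because $k$ is arbitrary. The bound for $y$ gives $\dot\rho=O(|u|^{-a})$. Integration in $v$ gives $\dot A_u=O(|u|^{-1-a})$. By \eqref{red},
\begin{equation}\label{tr}
\partial_u\dot Y_v+iA_u\,(0,\partial_v\psi)=r^{-2}n(y),
\end{equation}
where $n$ is a polynomial in $\nabla^{\le2}y$ and its conjugate, with coefficients $\cO(1)$ and no constant term. Along an incoming ray $\int|A_u|\,du\lesssim1$, and the same holds for angular derivatives. Since $a<1$, integration from $t=0$ gives
\[
|\dot Y_v|\lesssim v^{-1-a}+v^{-2}\int_{-v}^{-U}|u|^{-a}du\lesssim v^{-1-a}.
\]

Now assume the bounds with at most $j$ factors $u\partial_u$ or $v\partial_v$. Those with $j+1$ factors follow in four steps.
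\begin{itemize}
\item Derivatives of $\dot Y_v$ containing a factor $u\partial_u$ are bounded by \eqref{tr}.
\item Derivatives of $\dot Y,\eta,\dot A_u$ containing a factor $v\partial_v$ are bounded by their $\partial_v$ equations.
\item The derivatives $(u\partial_u)^{j+1}$ of $\dot Y,\eta,\dot A_u$, in this order, are bounded by integrating those equations from $t=0$.
\item The derivative $(v\partial_v)^{j+1}\dot Y_v$ is bounded by commuting \eqref{tr} and integrating in $u$ as above.\qedhere
\end{itemize}
\end{proof}

\section{The analysis in interior region}\label{S4}

\begin{proposition}\label{intp}
Let $d\in\cD^a$. For every $u_0$, on $\{u\ge u_0\}$ we have
\begin{equation}\label{int}
\begin{gathered}
F=\cO(\tau_+^{-1}\tau_-^{-1-a}),\qquad\phi=\cO_A(\tau_+^{-1}\tau_-^{-a}),\\
\alpha,\ D_v\psi=\cO_A(v^{-1-a})\quad\text{and}\quad\rho,\ \sigma=\cO(\tau_-^{-a})\quad\text{in }\cW .
\end{gathered}
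\end{equation}
\end{proposition}

It suffices to prove this for a fixed number of derivatives. Choose $U\ge|u_0|$ so that Proposition \ref{ext} holds with a few more.

\subsection{The conformal transform}
Let $t_*=t+2U+1$, with corresponding null coordinates $u_*,v_*$. On $\{t_*>r\}$ put
\[
(\tilde t,\tilde x)=\frac{(t_*,x)}{t_*^2-r^2},\qquad\tilde u=\frac1{4v_*},\qquad\tilde v=\frac1{4u_*},\qquad\tilde r\tilde\phi=r\phi .
\]
By conformal invariance, $(A,\tilde\phi)$ solves \eqref{MKG} in the new coordinates. We drop the tildes until the end of the proof. We thus have a smooth solution on $\{r<t\le2\}$. Null infinity is now $\{u=0\}$, and the region of interest lies in $\{t\le1\}$. Set
\[
c=1-a,\qquad \Lb=\partial_u,\qquad L=\partial_v,
\]
and let $e_1,e_2$ be orthonormal and tangent to the spheres. In this proof $Z$ ranges over the span of $S$ and the $\Omega_{\mu\nu}$. Write
\[
\phi_I=D_Z^I\phi,\qquad F_I=\mathcal L_Z^IF,\qquad W_I=(F_I,D\phi_I),\qquad W=(F,D\phi).
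\]

The slab $1\le t\le2$ is covered by a compact part of the original spacetime and by the region of Proposition \ref{ext}. Near $u=0$, the fields $Z$ are smooth combinations of $u\partial_u,\partial_v,\nabla$, and conversely. Hence on the slab
\begin{equation}\label{slab}
F_I(\Lb,e_j),\ D_{\Lb}\phi_I=O(u^{-c}),\qquad\phi_I\text{ and all other null components of }W_I\text{ are }O(1).
\end{equation}

\subsection{A monotone norm}
Identify a vector $(y^0,\vec y)$ with the Hermitian matrix $\frac12(y^0+\vec y\cdot\vec\sigma)$, where $\vec\sigma$ are the Pauli matrices. Then $y\le y'$ means that $y'-y$ is future causal. The position vector $vL+u\Lb$ has eigenvalues $v,u$ and spectral projections $L,\Lb$. Its power $c$ is
\[
X=v^cL+u^c\Lb .
\]
Fix a point $p$ with $t_p\le1$. Parametrize its future light cone $C_p$, up to $t=2$, by $q=p+s\ell$ with $\ell=(1,\theta)$ and $\theta\in\Sp$. Quantities without a subscript are evaluated at $q$.

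The L\"owner-Heinz inequality \cite[Chapter V]{Bh} states that $0\le P\le P'$ implies $P^c\le P'^c$. Since $q\ge p$, $q\ge s\ell$, and $\ell$ is a projection,
\begin{equation}\label{mono}
X\ge X_p,\qquad X\ge s^c\ell,\qquad X\ge2u^c\partial_t .
\end{equation}
Comparing eigenvalues gives $X_p\le2u_p^c\partial_t+v_p^{c-1}p\le2u_p^c\partial_t+v_p^{c-1}q$. Hence
\begin{equation}\label{Gam}
0\le du(X_p)\lesssim u^{1+c}\,\Gamma,\qquad\text{where }\ \Gamma:=u^{-c}\big(u_p^c\,u^{-1}+t_p^{c-1}\big).
\end{equation}
Put $\bar s=st_p/t\le\min\{s,t_p\}$ and $\nu=\frac12(1-\theta\cdot\omega_p)$. The variable $\nu$ is uniformly distributed in $[0,1]$. We have $4uv=4u_pv_p+2s(t_p-x_p\cdot\theta)\ge2st_p\nu$, so $u\gtrsim u_p+\nu\bar s$. Consequently
\begin{equation}\label{ang}
\int_{\Sp}u^{-c}d\theta\lesssim\bar s^{-c},\qquad\int_{\Sp}\Gamma\,d\theta\lesssim\bar s^{-1}.
\end{equation}

For a real $2$-form $G$ and a complex $1$-form $\Pi$ let
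\[
T[G,\Pi]_{\mu\nu}=G_{\mu\gamma}G_\nu{}^\gamma+\Re(\overline{\Pi_\mu}\Pi_\nu)-\mm_{\mu\nu}\big(\tfrac14G_{\gamma\delta}G^{\gamma\delta}+\tfrac12\overline{\Pi^\gamma}\Pi_\gamma\big),
\]
and write $T=T[W]$. Define norms by $|\cdot|_X^2=T[\cdot](X,X)$ and $|\cdot|_p^2=T[\cdot](X_p,X_p)$. By \eqref{mono} and the dominant energy condition,
\[
|\cdot|_p\le|\cdot|_X\quad\text{on }C_p .
\]
The norm $|\cdot|_X$ is comparable to $(uv)^{c/2}$ times the Euclidean norm in the rest frame of $X$. It gives the weight $u^c$ to $G(\Lb,e_j)$ and $\Pi(\Lb)$, the weight $v^c$ to $G(L,e_j)$ and $\Pi(L)$, and the weight $(uv)^{c/2}$ to the other components. We also have $Z=O(u)\Lb+O(v)L+O(v)e_j$. Inspection of the components gives
\begin{equation}\label{alg}
|\cdot|\lesssim u^{-c}|\cdot|_X,\qquad|\cdot|_p\lesssim t_p^c|\cdot|,\qquad|\iota_ZG|_X\lesssim t|G|_X,\qquad|\mm(\Pi,\Pi')|\lesssim(uv)^{-c}|\Pi|_X|\Pi'|_X .
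\end{equation}
The null forms $du$ and $du\wedge e_j$ have $|\cdot|_p\approx du(X_p)$. For a scalar $f$ we have $Df=D_{\Lb}f\,du+O(t^{-1}\sum|D_Zf|)$ and $|D_{\Lb}f|\lesssim u^{-1}\sum|D_Zf|$, with sums over a basis of the fields $Z$. So \eqref{Gam} implies
\begin{equation}\label{scal}
|Df|_p\lesssim u^c\,\Gamma\sum|D_Zf| .
\end{equation}

\subsection{The energy flux through light cones}

\begin{lemma}\label{flux}
Uniformly in $p$, $\ \iint_{C_p}\big(s^2\,T(X,\ell)+s^c|\phi|^2\big)\,ds\,d\theta\lesssim1$.
\end{lemma}

\begin{proof}
Let $\gamma=c^2$, so that $\max\{0,2c-1\}<\gamma<c$. The current $u^\gamma T(\cdot,\partial_t)$ has divergence $-\frac\gamma2u^{\gamma-1}T(L,\partial_t)$. By \eqref{slab} its energy on $t=2$ is finite. Integrating over $\{u\ge\epsilon\}$ and letting $\epsilon\to0$, we get
\[
\sup_t\int u^\gamma|D\phi|^2dx+\iint u^{\gamma-1}|D_L\phi|^2dx\,dt\lesssim1 .
\]
Since $|D_S\phi|\lesssim t|D_L\phi|+u|D\phi|$ and $\gamma<c$, this bounds $\iint t^{c-3}|D_S\phi|^2dx\,dt$. Hardy's inequality on the rays from the origin then bounds $\iint t^{c-3}|\phi|^2dx\,dt$. For $t\le1$, Cauchy-Schwarz on the segment $[t,2t]\times\{x\}$ gives
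\[
t^{c-2}|\phi(t,x)|^2\lesssim\int_t^{2t}\big(t'^{\,c-3}|\phi|^2+t'^{\,c-1-\gamma}u^\gamma|D\phi|^2\big)\,dt' .
\]
The cone $C_p$ is a graph over $x$, with $dx=s^2ds\,d\theta$. Integrating in $x$, we find
\begin{equation}\label{low}
\iint_{C_p}s^2t^{c-2}|\phi|^2\,ds\,d\theta\lesssim1 .
\end{equation}

Next let $\chi=(v^c-u^c)/r$. It solves $\Box\chi=0$, and it is the mean of the convex decreasing function $c\lambda^{c-1}$ over $[u,v]$. Therefore the current
\[
P_\mu=T_{\mu\nu}X^\nu+\tfrac12\chi\partial_\mu|\phi|^2-\tfrac12|\phi|^2\partial_\mu\chi
\quad\text{satisfies}\quad
\partial^\mu P_\mu=-\Big(\frac{cu^{c-1}+cv^{c-1}}2-\chi\Big)T(L,\Lb)\le0 .
\]
On $t=2$ we have $|P_0|\lesssim u^{-c}+u^{c-1}$, which is integrable. So $\iint_{C_p}s^2P(\ell)\,ds\,d\theta\le C$. Integrate by parts in $s$, and use $\partial_s\chi\le0$ and $0<\chi\lesssim t^{c-1}$. This gives
\[
\iint s^2T(X,\ell)\le C+\iint(s\chi+s^2\partial_s\chi)|\phi|^2\le C+C\iint st^{c-1}|\phi|^2\le C_\delta+\delta\iint s^c|\phi|^2
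\]
for every $\delta>0$. The last step uses \eqref{low} and $st^{c-1}\le\delta s^c+C_\delta s^2t^{c-2}$. On the other hand, Hardy's inequality in $s$, \eqref{slab} and \eqref{mono} give
\[
\iint s^c|\phi|^2\lesssim1+\iint s^{2+c}|D_\ell\phi|^2\le1+\iint s^2T(X,\ell).
\]
All these integrals are finite, since $C_p$ is compact. Take $\delta$ small.
\end{proof}

\subsection{The representation formula}
Use the gauge $A_\mu(p+y)=\int_0^1\lambda y^\nu F_{\nu\mu}(p+\lambda y)\,d\lambda$, in which $y^\mu A_\mu=0$. For any $f$,
\[
\Box f=\Box_Af-2i\partial_\mu(A^\mu f)+(i\partial^\mu A_\mu+A^\mu A_\mu)f .
\]
The field $A^\mu f$ is tangent to the hyperboloids centered at $p$. So its divergence does not contribute to Kirchhoff's formula $f(p)=-\frac1{4\pi}\iint s\,\Box f\,ds\,d\theta$, which holds when $f$ vanishes near $t=2$. On $C_p$, Maxwell's equation and $A(\ell)=0$ give
\[
|\partial^\mu A_\mu|\le s^{-2}\int_0^s\lambda^2|\phi||D_\ell\phi|\,d\lambda,\qquad|A^\mu A_\mu|\le\Big(s^{-1}\int_0^s\lambda\,T(\ell,\ell)^{1/2}d\lambda\Big)^2 .
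\]
Put $\cV=|\phi|^2+|\partial^\mu A_\mu|+|A^\mu A_\mu|$. Since $c<1$, Hardy's inequality, \eqref{mono} and Lemma \ref{flux} yield
\begin{equation}\label{pot}
\iint_{C_p}s^c\,\cV\lesssim\iint_{C_p}\big(s^c|\phi|^2+s^{2+c}T(\ell,\ell)\big)\lesssim1 .
\end{equation}

We apply the formula to the Cartesian components of $W_I$, multiplied by a cutoff in $t$ which equals $1$ for $t\le1$. On the neutral part $F_I$, the operator $\Box_A$ means $\Box$. The cutoff produces the terms $W_I$ and $D_tW_I$ on the slab. There, the $\Lb$ derivatives of $F_I(\Lb,e_j)$ and $D_{\Lb}\phi_I$ are $O(u^{-1-c})$. The $\Lb$ derivatives of the other components are $O(u^{-c})$, by \eqref{slab} and the null Maxwell equations for $F_I$, whose source is $O(u^{-c})$. All $L$ derivatives are $O(u^{-c})$. Thus \eqref{Gam} and \eqref{alg} give $|W_I|_p+|D_tW_I|_p\lesssim\Gamma$ on the slab. By \eqref{ang}, $t_p\iint s\,\Gamma\lesssim1$. We conclude that
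\begin{equation}\label{Kir}
t_p|W_I(p)|_X\lesssim1+\iint_{C_p}\big(t_ps\,|\Box_AW_I|_p+s\,\cV\,t|W_I|_X\big)\,ds\,d\theta .
\end{equation}

\subsection{The pointwise estimates}

\begin{lemma}\label{pw}
For all $I$ under consideration, $|W_I|_X\lesssim t^{-1}$ and $|\phi_I|\lesssim t^{-c}$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$ and define the finite, nonincreasing function
\[
K_k(\tau)=1+\sup\big\{t|W_I|_X:\ |I|\le k,\ \tau\le t\le2,\ u\ge\epsilon\big\}.
\]
No constant below depends on $\epsilon$. By \eqref{slab}, $K_k(1)\lesssim1$. Integrating $|D_t\phi_I|\lesssim u^{-c}t^{-1}K_k$ from the slab gives
\begin{equation}\label{phiI}
|\phi_I|\lesssim t^{-c}K_k(t)\qquad\text{for }|I|\le k .
\end{equation}
We shall prove, assuming $K_{k-1}\lesssim1$ when $k\ge1$, that
\begin{equation}\label{Vol}
t_p|W_I(p)|_X\lesssim1+\iint s\,\cV\,K_k(t_p+s)\,ds\,d\theta+\Big(\int s^{-c}K_k(t_p+s)^2ds\Big)^{1/2},\qquad|I|\le k .
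\end{equation}
Split the integrals at $s=\delta$ and use \eqref{pot}. This gives
\[
K_k(\tau)\le C\delta^{(1-c)/2}K_k(\tau)+CK_k(\tau+\delta)\qquad\text{for }\tau\le1 .
\]
With $\delta$ small and fixed, finitely many steps give $K_k\lesssim1$. So the lemma follows from \eqref{Vol} by induction.

\Part{1}{The case $k=0$} Differentiating \eqref{MKG} gives
\begin{equation}\label{wave}
\Box F_{\mu\nu}=-2\Im(D_\mu\phi\overline{D_\nu\phi})+|\phi|^2F_{\mu\nu},\qquad\Box_AD_\mu f=D_\mu\Box_Af+2iF_{\nu\mu}D^\nu f-iJ_\mu f .
\end{equation}
Take $f=\phi$. Both quadratic terms vanish if $D\phi$ is a multiple of $\ell$ and $F=\ell\wedge e$ with $e\perp\ell$. All the remaining components are controlled by $T(X,\ell)$. Computing in the rest frame of $X$, and using $|\mm(X,\ell)|\ge2u^c$, we get
\[
|\Box_AW|_X\lesssim\Big(\Big(\frac{T(X,\ell)}{|\mm(X,\ell)|}\Big)^{1/2}+|\phi|^2\Big)|W|_X\lesssim\big(u^{-c/2}T(X,\ell)^{1/2}+\cV\big)|W|_X .
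\]
By Cauchy-Schwarz, Lemma \ref{flux} and \eqref{ang},
\[
\iint\bar s\,u^{-c/2}T(X,\ell)^{1/2}K_0\lesssim\Big(\int s^{-2}\bar s^{\,2-c}K_0^2\,ds\Big)^{1/2}\le\Big(\int s^{-c}K_0^2\,ds\Big)^{1/2}.
\]
Together with \eqref{Kir}, this is \eqref{Vol}.

\Part{2}{The case $k\ge1$} Let $\Pi$ stand for any $1$-form $D\phi_J$ or $\phi_J\,\iota_ZF_{J'}$. The covariant Lie derivative of $Df$ along $Z$ is $DD_Zf+if\,\iota_ZF$. So the span of these forms is closed under differentiation. With a constant $c_Z$, we also have
\[
[\Box_A,D_Z]f=c_Z\Box_Af+2iZ^\mu F_{\nu\mu}D^\nu f+i\big(F_{\nu\mu}\partial^\nu Z^\mu-J(Z)\big)f .
\]
Call the sum of the lengths of the multi-indices in a product its order. Up to constants and complex conjugation, $\Box_A\phi_I$ is then a sum of terms
\[
\mm(\iota_ZF_J,\Pi),\qquad(F_J)_{\mu\nu}\,\phi_{J'},\qquad\Pi(Z)\,\phi_J\phi_{J'}
\]
of order at most $k-1$. Likewise $D_Z\Box_A\phi_I$ is a sum of such terms of order at most $k$. At most one factor in a term has order $k$.

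By induction and \eqref{alg}, the factors of lower order satisfy $|\Pi|_X+|F_J|_X\lesssim t^{-1}$ and $|\phi_J|\lesssim t^{-c}$. By \eqref{phiI}, a factor of order $k$ satisfies the same bound multiplied by $K_k$. Thus \eqref{alg} gives $|D_Z\Box_A\phi_I|\lesssim u^{-c}t^{-1-c}K_k$, and \eqref{scal} gives
\[
|D\Box_A\phi_I|_p\lesssim\Gamma\,t^{-1-c}K_k .
\]
By \eqref{wave}, the other terms of $\Box_AW_I$ have order at most $k$ and are of the forms $\Pi\wedge\Pi'$, $F_{\nu\mu}\Pi^\nu$, $\phi_J\phi_{J'}F_{J''}$ and $\phi_J\phi_{J'}\Pi$. Their norms $|\cdot|_X$ are bounded by a constant times
\[
\big((uv)^{-c/2}t^{-2}+t^{-1-2c}\big)K_k\lesssim u^{-c}t^{-2}K_k\le\Gamma\,t^{-1-c}K_k .
\]
Finally, \eqref{ang} gives $\iint t_ps\,\Gamma\,t^{-1-c}K_k\lesssim\int t^{-c}K_k\,ds\le\int s^{-c}K_k\,ds$. This proves \eqref{Vol}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{intp}]
A boost has the form $\omega_i(v\partial_v-u\partial_u)+\frac tr\nabla\omega_i$. It follows that, where $r\gtrsim t$, the brackets of $Z$ with the weighted frame $u^c\Lb$, $v^cL$, $(uv)^{c/2}e_j$ are combinations of that frame. The coefficients are bounded together with all their $Z$ derivatives. So Lemma \ref{pw} also bounds the $Z$ derivatives of each null component, with the weight of that component.

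Now restore the tildes. On $\{u\ge-U\}$ the fields $Z$ of this proof define the same classes $\cO$ as those of Section \ref{S2}. We have $\phi=4\tilde u\tilde v\tilde\phi$, $\partial_v=-4\tilde u^2\partial_{\tilde u}$ and $\partial_u=-4\tilde v^2\partial_{\tilde v}$. Hence $\phi=\cO_A(\tilde u\tilde v^a)$, and in $\cW$
\[
\alpha,\ D_v\psi=\cO_A(\tilde u^{1+a}),\qquad\ab=\cO(\tilde v^{1+a}).
\]
Where $\tilde u\approx\tilde v$ we get $F=\cO(\tau_+^{-2-a})$. Integrating the equations for $\partial_v\rho$ and $\partial_v\sigma$ from that region gives $\rho,\sigma=\cO(\tau_-^{-a})$. These bounds are \eqref{int}.
\end{proof}

\subsection{The radiation field}

\begin{proposition}\label{rad}
If a solution satisfies \eqref{int} for every $u_0$, then the future temporal gauge and the radiation field $R$ exist. In this gauge, on each $\{u\ge u_0,\ v\ge1\}$,
\begin{equation}\label{asy}
(A,\phi)=\zeta\cdot(\cB,r^{-1}\Phi)+\cO(\tau_+^{-1-a}),\qquad\lim_{v\to\infty}(\rho,\sigma)=(Q,\curl\cB).
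\end{equation}
If $d\in\cD^a$, then $R\in\cR^a$ and
\begin{equation}\label{plus}
(\rho^h,\sigma^h)|_{z=1}=(\bq[R],-\bp[R]).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{null}, $\partial_v\ab=\cO(v^{-2}\tau_-^{-a})$. Hence $\ab=\cA+\cO(v^{-1}\tau_-^{-a})$ with $\cA=\cO(\tau_-^{-1-a})$. In Cartesian components this gives
\[
f:=E-\partial_t(\zeta\cB)=\cO(\tau_+^{-2}\tau_-^{-a}).
\]
The potential $A=-\int_t^\infty E\,dt$ defines the future temporal gauge, and it equals $\zeta\cB-\int_0^\infty f(t+s,x)\,ds$. A field $Z$ acts under this integral as $Z$ plus a constant multiple of $s\partial$. For $u\ge u_0$ we have $s\lesssim\tau_-(t+s,x)$. So the integral is $\cO(\tau_+^{-1-a})$.

In particular $A(Z)=\cO(1)$, and $\cO_A$ agrees with $\cO$. Then $\partial_v\psi=D_v\psi-iA_v\psi=\cO(v^{-1-a})$, which gives the expansion of $\phi$. The limits of $\rho$ and $\sigma$ exist by their $\partial_v$ equations, and they vanish as $u\to+\infty$. The $\partial_u$ equations in \eqref{null} identify them.

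Let $d\in\cD^a$. For $u\le-U$, Proposition \ref{ext} gives the gauge invariant bounds
\[
\ab=\cO(|u|^{-1-a}+v^{-1}),\qquad\psi=\cO_A(|u|^{-a}),\qquad\dot\rho,\ \dot\sigma=\cO(|u|^{-a}).
\]
As $v\to\infty$ in the temporal gauge, $D_u\to\partial_u$ and $\sD\to\nabla+i\cB$, with $\cB=\cO(1)$. The number of derivatives was arbitrary, so $R\in\cR^a$. Letting $u\to-\infty$ in the limits of $\rho$ and $\sigma$ gives \eqref{plus}.
\end{proof}

\section{The backward problem, part 1: existence}\label{S5}

\subsection{A linear estimate}
We use two choices of a domain $\cM$ and a weight $\kappa$.
\begin{itemize}
\item[(I)] $\cM=\{u\ge U,\ v\ge V\}$ with $V\ge U\ge1$, and $\kappa=t^bu^{1+b}$ with $0<b<a$.
\item[(II)] $\cM=\{t\ge0,\ v\ge V,\ u\ge u_0\}$ with $V\ge10(U+2)$ and $-\infty\le u_0\le0$, and
\[
\kappa=v^{1+a}\Big(\frac v{U+2-u}\Big)^N
\]
with $N$ large. In this case all unknowns and sources vanish for $u\ge U+1$.
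\end{itemize}
Each domain contains the causal future of its points. Put
\[
\|f\|^2=\int_\cM\kappa\,\tau_+^{-1}|f|^2dx\,dt,\qquad\|\Psi\|_k=\sum_{|I|\le k}\big(\|\partial Z^I\Psi\|+\|\tau_-^{-1}Z^I\Psi\|\big).
\]
Apply Sobolev's inequality on a region of volume $\approx\tau_+^3\tau_-$, on which $u$ and $v$ are at least their values at the given point. It gives
\begin{equation}\label{Sob}
|Z^I\Psi|\lesssim\tau_+^{-1}(\tau_-/\kappa)^{1/2}\|\Psi\|_{|I|+3}.
\end{equation}
The constant is independent of $V$, and in case (I) also of $U$. Note that $\tau_-\lesssim\kappa$.

\begin{lemma}\label{lin}
Every smooth $\Psi$ with $\|\Psi\|_0<\infty$ satisfies
\[
\|\Psi\|_0\le\Lambda\|\tau_+\Box\Psi\|,\qquad\Lambda=C_b\ \text{ in case (I)},\qquad\Lambda=C_U/N\ \text{ in case (II)}.
\]
If $\|\tau_+Z^If\|<\infty$ for all $I$, then $\Box\Psi=f$ has a unique solution with all $\|\Psi\|_k$ finite.
\end{lemma}

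\begin{proof}
First let $\Psi$ have bounded support. The multiplier $\kappa\partial_t$ has fluxes of the favorable sign on the past boundary of $\cM$. Hence
\[
\int_\cM\min\{\partial_u\kappa,\partial_v\kappa\}|\partial\Psi|^2\lesssim\int_\cM\kappa|\Box\Psi||\partial\Psi| .
\]
The minimum is at least $b\kappa/t$ in case (I) and $N\kappa/(2v)$ in case (II). This bounds $\|\partial\Psi\|$.

For the lower order term use the future causal vector field
\[
\Xi=t^{b-1}u^b(\partial_t+t^{-1}S)\quad\text{in case (I)},\qquad\Xi=\frac\kappa{v(U+2-u)}\,\partial_u\quad\text{in case (II)}.
\]
In both cases $|\Xi|\lesssim\kappa\tau_+^{-1}\tau_-^{-1}$ and $\partial_\mu\Xi^\mu\gtrsim\kappa\tau_+^{-1}\tau_-^{-2}$, uniformly in large $N$. Integrating $\partial_\mu(|\Psi|^2\Xi^\mu)$ gives $\|\tau_-^{-1}\Psi\|\lesssim\|\partial\Psi\|$.

For general $\Psi$, cut off at $\tau_+\approx n$. The commutator with $\Box$ is $O(\tau_+^{-1}|\partial\Psi|+\tau_+^{-2}|\Psi|)$ there, so its contribution tends to zero as $n\to\infty$. For existence, cut off $f$ in the same way and apply the advanced fundamental solution. Then commute with $Z^I$ and pass to the limit.
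\end{proof}

\subsection{The correction of an approximate solution}
The residual of a pair $\Psi^0=(A^0,\phi^0)$ is $G=(\partial^\mu F^0_{\mu\nu}+J^0_\nu,\ \Box_{A^0}\phi^0)$. We look for $(A,\phi)=\Psi^0+\Psi$, with $\Psi=(B,\varphi)$, such that
\begin{equation}\label{Lor}
\Box B_\nu=-\partial^\mu F^0_{\mu\nu}-J_\nu,\qquad\Box_A\phi=0 .
\end{equation}
This system has the form $\Box\Psi=-G+\mathcal Q(\Psi^0+\Psi)-\mathcal Q(\Psi^0)$. Here $\mathcal Q(\Psi)$ is a sum of terms $\Psi\partial\Psi$ and $\Psi^3$ with constant coefficients.

\begin{lemma}\label{cor}
Let $\Psi^0=\cO(\tau_+^{-1})$ on $\cM$, and put $\mu=\sum_{|I|\le9}\sup\tau_+|Z^I\Psi^0|$. Suppose that $\Lambda(\mu+\mu^2)$ is below a small absolute constant. Suppose that all $\|\tau_+Z^IG\|$ are finite. Suppose also that those with $|I|\le8$ are small enough, in terms of $\mu$, $\Lambda$ and the constants in \eqref{Sob}. Then there is $\Psi$ such that $\Psi^0+\Psi$ solves \eqref{MKG}, and
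\[
\|\Psi\|_k\lesssim\sum_{|I|\le k}\|\tau_+Z^IG\|\qquad\text{for all }k.
\]
The same bounds hold on $\cM\cap\{v\ge V'\}$, uniformly in $V'\ge V$.
\end{lemma}

\begin{proof}
Iterate \eqref{Lor}, using Lemma \ref{lin}. In the norm $\|\cdot\|_8$, the terms linear in $\Psi$ contribute at most $C\Lambda(\mu+\mu^2)\|\Psi\|_8$. In the other terms, all factors $\Psi$ but one are bounded pointwise by \eqref{Sob}. So the iteration is a contraction on a small ball.

Let $|I|=k\ge9$. The terms in which all of $Z^I$ falls on one factor $\Psi$ contribute at most $\frac12\|Z^I\Psi\|_0$. This needs only the smallness already assumed, whatever the value of $k$. By \eqref{Sob}, the other terms containing $\Psi$ are bounded by a polynomial in $\|\Psi\|_{k-1}$. By induction the iterates are bounded in every norm, and the limit is $\cO(\tau_+^{-1})$. We may now read the equation as a linear one for $\Psi$. The same induction then gives the stated bounds on each subdomain.

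Finally, $\Box_A\phi=0$ implies $\partial^\nu J_\nu=0$. So $\Box\,\partial^\nu B_\nu=0$, and Lemma \ref{lin} gives $\partial^\nu B_\nu=0$. Thus \eqref{Lor} implies \eqref{MKG}.
\end{proof}

\subsection{The solution near timelike infinity}\label{near}
Let $R\in\cR^a$, and recall \eqref{BQ}. Use case (I) with $b=a/2$ and $V=U$. Take
\[
\Psi^0=\zeta\cdot\big(\cB+2r^{-1}Q\,du,\ r^{-1}\Phi\big)=\cO(\tau_+^{-1}\tau_-^{-a}).
\]
Where $\zeta=1$ we have $\rho=Q$, and the first line of \eqref{red} holds exactly. The second line has error $\cO(\tau_-^{-a})$. By the choice of $Q$, the equation for $\partial_u\rho$ has error $\cO(r^{-1}\tau_-^{-a})$. These two errors enter $G$ with the factors $r^{-3}$ and $r^{-2}$. Where $\zeta\ne1$ we have $\tau_-\approx\tau_+$. Hence
\[
G=\cO(\tau_+^{-3}\tau_-^{-a}),\qquad\|\tau_+Z^IG\|^2_{\{v\ge V'\}}\lesssim\int_{V'}^\infty\!\!\int_0^vv^{b-3}u^{1+b-2a}\,du\,dv\lesssim V'^{-a}.
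\]
Since $\mu\lesssim U^{-a}$, Lemma \ref{cor} applies for large $U$. Fix such a $U$. We obtain a solution on $\{u\ge U\}$. Using \eqref{Sob} with $V'=v$, we find $\Psi=\cO(\tau_+^{-1-a}w^{a/4})$.

Next we remove the factor $w^{a/4}$. Let $\xi=\int_v^\infty A_v\,dv=\cO(v^{-a}w^{a/4})$, and change gauge by $-\zeta\xi$. For $u\le v/4$ we then have
\[
A_v=0,\qquad A_u\to0\ \text{ as }v\to\infty,\qquad Y=Y_\infty+\cO(v^{-a}w^{a/4}).
\]
Integrating the equation for $\partial_v\rho$ from $v=4u$ shows that $\rho=\cO(\tau_-^{-a})$, and that $\rho$ has a limit. By the equation for $\partial_u\rho$, this limit is $Q$. Therefore
\begin{equation}\label{rhoY}
\rho=Q+\dv(\cB-\sA)-\int_v^\infty\Im(\psi\overline{\partial_v\psi})\,dv,\qquad A_u=\int_v^\infty2r^{-2}\rho\,dv .
\end{equation}
Now \eqref{red} gives $\partial_u\partial_vY=\cO(v^{-2}\tau_-^{-a})$. Integration from $u=v/4$ gives $\partial_vY=\cO(v^{-1-a})$. Writing $Y_*$ for this solution, we have shown that
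\[
Y_*=Y_\infty+\cO(v^{-a}),\qquad(A,\phi)=\cO(\tau_+^{-1}\tau_-^{-a}).
\]

\subsection{An approximate solution of high order}
We now work in $\{t\ge0,\ u\le U+2,\ v\ge10(U+2)\}$. For any $Y=Y_\infty+\cO(w^{-a})$, define $\rho$ and $A_u$ by \eqref{rhoY} and put $A_v=0$. This determines a pair $\Psi^0[Y]=\cO(v^{-1})$, the right side $\cN[Y]$ of \eqref{red}, and the error
\[
\mathcal G[Y]=r^2\partial_u\partial_vY-\cN[Y].
\]
The quantities $Y$, $\rho$ and $rA_u$ are $\cO(1)$. So for two such functions and any $n\ge0$,
\begin{equation}\label{Lip}
Y-Y'=\cO(v^{-a}w^{-n})\quad\Longrightarrow\quad\cN[Y]-\cN[Y']=\cO(v^{-a}w^{-n}).
\end{equation}
Let $\mathcal If=\int_v^\infty\int_u^{U+2}r^{-2}f\,du\,dv$. Then $r^2\partial_u\partial_v\mathcal If=f$, and
\begin{equation}\label{gain}
f=\cO(\tau_-^{-a})\ \Rightarrow\ \mathcal If=\cO(v^{-a}),\qquad f=\cO(v^{-a}w^{-n})\ \Rightarrow\ \mathcal If=\cO(v^{-a}w^{-n-1}).
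\end{equation}

Take $A^h$ from Lemma \ref{hom}, with $Q^h=Q(-\infty)$ and $\cB^h=\cB(-\infty)$. Let $\beta$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
\[
Y_0=Y_\infty+\beta(u-U)(Y_*-Y_\infty)+\beta(-1-u)\,(\sA^h-\cB^h,0),\qquad Y_{n+1}=Y_n-\mathcal I\mathcal G[Y_n].
\]
For $u\le-2$, the quantities $Y_0,\rho,rA_u$ differ from those of the exact solution $(A^h,0)$ by $\cO(|u|^{-a})$. Moreover the difference in $Y$ is independent of $v$. Hence $\mathcal G[Y_0]=\cO(\tau_-^{-a})$ there, and the same bound is immediate for $-2\le u\le U$. For $U\le u\le U+1$ the error is $\cO(v^{1-a})$, and for $u\ge U+1$ it vanishes. Therefore $Y_1-Y_0=\cO(v^{-a})$.

We have $\mathcal G[Y_{n+1}]=\cN[Y_n]-\cN[Y_{n+1}]$. By \eqref{Lip}, \eqref{gain} and induction,
\[
Y_{n+1}-Y_n,\ \ \mathcal G[Y_{n+1}]=\cO(v^{-a}w^{-n}),\qquad Y_n=Y_*\ \text{ for }u\ge U+1 .
\]

Let $\Psi^0=\Psi^0[Y_{N+1}]$, continued by the exact solution for $u\ge U+1$, and let $G$ be its residual. The component $G_v$ vanishes. The angular and scalar parts have size $r^{-3}|\mathcal G|$. The identity $\partial^\nu G_\nu=\Im(\phi^0\overline{\Box_{A^0}\phi^0})$ then gives $\partial_v(r^2G_u)=\cO(v^{-2-a}w^{-N})$. Up to sign, $r^2G_u$ is the error in the equation for $\partial_u\rho$. By \eqref{BQ} it tends to zero as $v\to\infty$. We conclude that
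\begin{equation}\label{res}
G=\cO(v^{-3-a}w^{-N}),\qquad G=0\ \text{ for }u\ge U+1 .
\end{equation}

\subsection{The global solution}

\begin{proposition}\label{exist}
For each $R\in\cR^a$ there is $d\in\cD^a$ with $\bR_+d=R$. If $R$ ranges over a bounded set, then so does $d$.
\end{proposition}

\begin{proof}
Use case (II) with $u_0=-\infty$. Let $\mu_0$ be the value of $\mu$ for $\Psi^0[Y_0]$, continued as above. It does not depend on $N$. Choose $N$ so that the first condition of Lemma \ref{cor} holds for $\mu=\mu_0+1$.

We have $\Psi^0-\Psi^0[Y_0]=\cO(v^{-1-a})$, so $\mu\le\mu_0+1$ once $V$ is large. By \eqref{res}, $\|\tau_+Z^IG\|^2\lesssim V'^{-a}$ on $\{v\ge V'\}$. So Lemma \ref{cor} applies for large $V$. It gives a solution on $\{t\ge0,\ v\ge V\}$, and \eqref{Sob} gives $\Psi=\cO(v^{-1-a})$.

This domain contains the slice $t=2V$. Proposition \ref{EMthm} extends the solution, up to gauge, to all of $\R^{1+3}$. On $\{t=0,\ r\ge2V\}$ we have $(A,\phi)=(A^h,0)+\cO(r^{-1-a})$. By Lemma \ref{hom}(3), the data satisfy \eqref{data}.

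On each $\{u\ge u_0,\ v\ge V\}$ we have $A=\cO(\tau_+^{-1}\tau_-^{-a})$, and $(\ab,\psi)\to R$ as $v\to\infty$. The gauge function $-\int_t^\infty A_0\,dt=O(\tau_+^{-a})$ leads to the future temporal gauge and does not change this limit. Finally, pass to the gauge $x^iA_i=0$ on $t=0$, by a gauge function vanishing at the origin. The resulting datum $d$ satisfies $\bR_+d=R$.
\end{proof}

\section{The backward problem, part 2: uniqueness}\label{S6}

\begin{proposition}\label{uniq}
Let $(A_j,\phi_j)$, $j=1,2$, be solutions in the future temporal gauge which satisfy \eqref{asy} with the same radiation field. Then they coincide.
\end{proposition}

\begin{proof}
\Part{1}{Near timelike infinity} By \eqref{asy}, the difference of the currents is $J_1-J_2=\cO(\tau_+^{-2-a}\tau_-^{-1-a})$. Use case (I) on $\{u\ge1\}$, with $b=a/2$, to solve $\Box B=-(J_1-J_2)$. By \eqref{Sob}, $B=\cO(\tau_+^{-1-a/4})$.

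Both $\partial^\nu B_\nu$ and then $F_1-F_2-dB$ solve the free wave equation and have finite norm $\|\cdot\|_0$. By Lemma \ref{lin} they vanish. Thus $A_1-A_2-B=d\xi$. Integrating from infinity along the rays through the origin, we may take $\xi=\cO(\tau_+^{-a/4})$.

The pair
\[
\Psi=(B,\ e^{i\xi}\phi_1-\phi_2)=\cO(\tau_+^{-1-a/4})
\]
solves \eqref{Lor} with $\Psi^0=(A_2,\phi_2)$ and $G=0$. Hence
\[
\tau_+|\Box\Psi|\lesssim\tau_-^{-a/4}\big(|\partial\Psi|+\tau_-^{-1}|\Psi|\big).
\]
In case (I) with $b=a/8$, the norm $\|\Psi\|_0$ is finite. On $\{u\ge U\}$, Lemma \ref{lin} gives $\|\Psi\|_0\lesssim U^{-a/4}\|\Psi\|_0$. So $\Psi=0$ there if $U$ is large. Both gauges are temporal, so $\partial_t\xi=0$ and hence $\xi=0$. The two solutions coincide for $u\ge U$.

\Part{2}{A strip $u_0\le u\le U$} Put each solution into the null gauge near null infinity, by means of $\xi_j=\int_v^\infty(A_j)_v\,dv=\cO(v^{-a})$ as in Section \ref{near}. Then $Y_j=Y_\infty+\cO(v^{-a})$, and \eqref{rhoY} holds by \eqref{asy}. Therefore
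\[
Y_1-Y_2=\mathcal I\big(\cN[Y_1]-\cN[Y_2]\big).
\]
By \eqref{Lip} and \eqref{gain}, the two solutions now differ by $\cO(v^{-n})$ in the strip, for every $n$. They still agree for $u\ge U$.

Repeat the construction of Part 1 in case (II), with this finite $u_0$. By the uniqueness in Lemma \ref{lin}, $B$ does not depend on $N$. Hence $B=\cO(v^{-n})$ for every $n$. The same holds for $\xi$, obtained by integrating along $\partial_t$ from $\{u\ge U\}$, and so for $\Psi$. Moreover $\tau_+|\Box\Psi|\lesssim|\partial\Psi|+\tau_-^{-1}|\Psi|$, with a constant independent of $N$. Lemma \ref{lin} gives $\|\Psi\|_0\lesssim N^{-1}\|\Psi\|_0$, and so $\Psi=0$.

The solutions are thus gauge equivalent on the ball $\{t=2V,\ u\ge u_0\}$. By Proposition \ref{EMthm} they are gauge equivalent on $\{u\ge u_0\}$. In the temporal gauges, the gauge function is independent of $t$ and acts trivially for $u\ge U$. So the solutions coincide on $\{u\ge u_0\}$, and $u_0$ is arbitrary.
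\end{proof}

\section{The proofs of the main theorems}\label{S7}

\subsection{The proof of Theorem \ref{T1}}
Propositions \ref{intp} and \ref{rad} show that $\bR_+$ maps $\cD^a$ into $\cR^a$, and bounded sets to bounded sets. By Propositions \ref{exist} and \ref{uniq} it is bijective, and its inverse also preserves boundedness.

Let $d_n\to d$ in $C^\infty_{loc}$ within a bounded set. By Proposition \ref{EMthm} and the uniform bounds \eqref{int}, the solutions converge locally in the future temporal gauge. The remainder in \eqref{asy} is uniform, so $\bR_+d_n\to\bR_+d$ in $C^\infty_{loc}$. A bounded subset of $\cD^a$ is precompact in $C^\infty_{loc}$, and its closure lies in $\cD^a$. Together with injectivity, this gives the continuity of the inverse.

For \eqref{energy}, equate the energy in $\{t=0,\ r\le2V\}$ with the flux through $\{v=V\}$. With the normalization of \eqref{energy}, this flux is
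\[
\int_{-V}^V\int_{\Sp}\Big(|\ab|^2+|D_u\psi+\phi|^2+r^{-2}\big(\rho^2+\sigma^2+|\sD\psi|^2\big)\Big)\,d\omega\,du .
\]
The integrand is $O(\tau_-^{-2-2a}+V^{-2})$, and it converges locally uniformly to $|\cA|^2+|\partial_u\Phi|^2$. Let $V\to\infty$.

Finally, let $(\cA,\Phi)=\bR_+(-E,H,\phi_0,-\phi_1)$. Time reflection gives $\bR_-d\,(s)=(-\cA(-s),\Phi(-s))$. So all the statements hold for $\bR_-$ as well.\qed

\subsection{The proof of Theorem \ref{T2}}
The first statement follows from Theorem \ref{T1}. On bounded subsets of $\cR^{b'}$, convergence in $C^\infty_{loc}$ implies convergence in $\cR^b$ for each $b<b'$. Hence $\bS$ and $\bS^{-1}$ are sequentially continuous on the metrizable space $\bigcap_{0<b<a}\cR^b$.

Let $d=\bR_-^{-1}R$, and let $F^h$ be its homogeneous field. Time reflection changes the sign of $\rho$ and preserves $\sigma$. So \eqref{plus} and its reflection give
\[
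(\rho^h,\sigma^h)|_{z=1}=(\bq[\bS R],-\bp[\bS R]),\qquad(\rho^h,\sigma^h)|_{z=-1}=(\bq[R],\bp[R]).
\]
Now \eqref{match} follows from Lemma \ref{hom}(2).\qed

\subsection{The proof of Theorem \ref{T3}}
Let $R=(0,\Phi(s))$ with $\Phi\in C_c^\infty(\R)$. Put $\varrho(s)=\int_{-\infty}^s\Im(\Phi\overline{\Phi'})$, and assume that $\varrho(+\infty)=0$. By uniqueness the solution is spherically symmetric, so $\ab=\alpha=\sD\psi=0$. Since $\bq[R]=\bp[R]=0$, we have $F^h=0$.

The reflection of the construction in Section \ref{near} shows that the solution vanishes for $v\le v_0$, for some $v_0$. Propositions \ref{ext} and \ref{intp}, with $a=3/4$, give
\[
|\rho\psi|\lesssim\langle u\rangle^{-3/2}\ \text{ for }t\ge0,\qquad|\rho\psi|\lesssim\langle v\rangle^{-3/2}\ \text{ for }t\le0 .
\]
Integrate the equation $D_vD_u\psi=-ir^{-2}\rho\psi$ along an outgoing ray, in the past temporal gauge. For $u<v_0$ this gives
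\[
u^2|\partial_u\Phi_+(u)|=\Big|\int_{v_0}^\infty\frac{u^2}{r^2}\exp\Big(i\int_{v_0}^vA_v\Big)\rho\,\psi\,dv\Big| .
\]
Let $u\to-\infty$. The part $v\ge|u|$ is $O(|u|^{-1/2})$. By the reflection of \eqref{asy}, we have $A_v\to0$, $\rho\to\varrho$ and $\psi\to\Phi$, locally uniformly in $v$. Dominated convergence on $v\le|u|$ yields
\[
\lim_{u\to-\infty}u^2|\partial_u\Phi_+(u)|=\Big|\int_\R\varrho\,\Phi\,ds\Big| .
\]

Take $\Phi(s)=f(s+3)+g(s)+\overline{f(s-3)}$, where $f,g\in C_c^\infty(-1,1)$, $g$ is real, and $m=\int\Im(f\overline{f'})\ne0$. Then $\varrho(+\infty)=0$. The last integral equals $m\int g$ plus a number independent of $g$, so it is nonzero for a suitable $g$. It is homogeneous of degree three in $\Phi$. It therefore stays nonzero when $\Phi$ is multiplied by a small positive constant.\qed

\end{document}
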